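\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\two}{{\textstyle\bigwedge^2}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inprod}[2]{\langle #1,#2\rangle}
\newcommand{\hH}{\widehat H}

\begin{document}

\title[The Maxwell limit of lattice gauge theory]{The Maxwell limit of compact $U(1)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wilson's $U(1)$ lattice gauge theory is expected to describe free photons at long distances. At fixed coupling in four dimensions, however, convergence has been known only in the current sector, which does not detect the photon. We find the limit of the whole field strength, in every dimension $d\ge4$ and at every coupling, for the state defined by zero boundary conditions. It is a multiple of the free Maxwell field plus an independent white noise. The Maxwell term is absent below a critical inverse coupling, is present above it, and has asymptotically its bare strength at weak coupling. Normality is proved by a martingale-type criterion, resembling the multivariate exchangeable pairs method of Chatterjee and Meckes, whose conditions we verify by reflection positivity.
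\end{abstract}
\maketitle

\section{Introduction}

Lattice gauge theory was introduced by Wilson \cite{wilson} as a way of discretizing gauge fields without losing gauge invariance. When the gauge group is $U(1)$, an angle $\theta(e)$ is attached to each edge of $\Z^d$, and a configuration has weight
$$\exp\Big(\beta\sum_p\cos\dd\theta(p)\Big),$$
where $\dd\theta(p)$ is the oriented sum of the angles around the plaquette $p$. Let $\mu_\beta$ be the infinite-volume limit of this measure with $\theta=0$ on the boundary. The field strength is $F(p)=\sin\dd\theta(p)$, and we write $U=U(\beta)=\E\cos\dd\theta(p)$. A plaquette is specified by a base point $x$ and a pair $I$ of directions. For a smooth two-form $f=(f_I)$ on $\R^d$, put
$$F(f_L)=L^{-d/2}\sum_{x,I}f_I(x/L)\,F(x,I).$$
In four dimensions, sending $L\to\infty$ with $\beta$ fixed is the canonical continuum limit.

At weak coupling (large $\beta$) this limit should be the free electromagnetic field. Let $\Pi$ be the orthogonal projection of square-integrable two-forms onto the divergence-free ones, and let $\Pi^\perp=1-\Pi$. The \emph{free Maxwell field} is the centered Gaussian field in which $f$ has variance $\|\Pi^\perp f\|^2$. Away from the origin, the kernel $M_{IJ}(x)$ of $\Pi^\perp$ is smooth and homogeneous of degree $-d$.

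Guth \cite{guth} and Fr\"ohlich and Spencer \cite{fs} proved that the four-dimensional theory has a non-confining phase, and \cite{fs} shows that this phase is massless. Their arguments are carried out for the Villain form of the action at weak coupling, and they give bounds on correlations. The continuum limit was taken up by Gross \cite{gross} for $d=3$, where $\beta$ diverges as the mesh shrinks, and by Driver \cite{driver} for $d=4$. For the Wilson action, both prove convergence in the \emph{current sector}, that is, for exact test forms $f=\dd a$. The variance in this sector is fixed by an integration by parts, and the limit has the same form in the confining phase as in the massless phase. The two phases are distinguished by the remaining test forms, which are the ones that feel magnetic monopoles. To our knowledge, for the Wilson action with $d\ge4$ at fixed large $\beta$, neither the limiting variance nor asymptotic normality has been established for these forms. We prove both, for all $\beta$.

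\begin{thm}\label{main}
Let $d\ge4$ and $\beta>0$. There is a number $K=K(\beta)\in[0,\beta U]$ such that, under $\mu_\beta$, every smooth compactly supported two-form $f$ satisfies
\begin{equation}\label{mgf}
\lim_{L\to\infty}\E e^{F(f_L)}=\exp\left(\frac{K}{2\beta^2}\|\Pi^\perp f\|^2+\frac{\beta U-K}{2\beta^2}\|f\|^2\right).
\end{equation}
Moreover, as $|x|\to\infty$,
\begin{equation}\label{pointwise}
\E\big[F(x,I)F(0,J)\big]=\frac{K}{\beta^2}M_{IJ}(x)+o(|x|^{-d}).
\end{equation}
\end{thm}

Thus the finite-dimensional distributions of $F$ converge, with all moments, to those of $\sqrt K/\beta$ times the Maxwell field plus an independent white noise. The white noise does not contribute to correlations at distinct points. For $d=4$ and $I=J=\{1,2\}$, for example, the main term of \eqref{pointwise} is
$$\frac{K}{\pi^2\beta^2}\cdot\frac{x_3^2+x_4^2-x_1^2-x_2^2}{|x|^6}.$$
If $f$ is exact, then $K$ cancels from \eqref{mgf}, and one recovers convergence in the current sector. The second theorem says when the photon is present.

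\begin{thm}\label{charge}
For $d\ge4$, the function $K$ satisfies $K(\beta+\beta')\ge K(\beta)+K(\beta')$. There is $\beta_c\in(0,\infty)$ such that $K(\beta)=0$ for $\beta<\beta_c$ and $K(\beta)>0$ for $\beta>\beta_c$. Finally, $K(\beta)/\beta\to1$ as $\beta\to\infty$.
\end{thm}

In particular, the relative size of the white noise tends to zero at weak coupling. We make no claim about the value of $K(\beta_c)$, about other Gibbs states, or about scaling limits of Wilson loops.

The proof of normality rests on a martingale-type criterion whose conditions resemble those of Chatterjee and Meckes \cite{cm}, who extended Stein's method of exchangeable pairs \cite{stein} to random vectors and to continuous symmetries. One moves a random vector $X$ by a symmetry close to the identity, obtaining $X'$ with the same law. Then $X$ is nearly Gaussian if
\begin{enumerate}
\item the conditional mean of $X'-X$ is nearly linear in $X$;
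\item the conditional covariance of $X'-X$ is nearly deterministic;
\item the third moment of $X'-X$ is negligible.
\end{enumerate}
Our symmetry is translation by $\epsilon L$ lattice steps, which becomes continuous in the limit. We apply it to the integer-valued flux field dual to $\theta$. Reflection positivity bounds conditional means in terms of covariances, so (1) follows once the covariance is identified; for this we compare coordinate reflections with diagonal ones. For (2), reflection positivity shows that a conditional variance is almost monotone in the length scale. Its expectation is almost constant, so it can be replaced by a quantity at a fixed scale. That quantity is treated by the same method in one dimension fewer, until only the ergodic theorem is needed.

The paper is arranged as follows. Section \ref{abstract} states two abstract normal approximation theorems: one for pairs with the same law, and one for reflection positive random two-forms. Section \ref{proof} deduces the second from the first. Section \ref{gauge} applies it to the gauge theory and proves Theorems \ref{main} and \ref{charge}.

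\medskip

\noindent{\bf Related work.}
Dario and Wu \cite{dw} found the two-point asymptotics of the Villain spin model at low temperature by homogenization, and suggested that their method extends to abelian gauge theory. Recent Gaussian limits for gauge fields, such as \cite{cqs,ryz}, let $\beta$ diverge with the mesh. In three dimensions the $U(1)$ theory confines at every fixed coupling \cite{gm,tomar}.

The principle that a field with a free two-point function is itself free is the Jost--Schroer theorem; see \cite{pohl} for massless relativistic fields. Spectral representations from coordinate and diagonal reflections are used for spin systems in \cite{adc}, and rotational invariance of spin two-point functions is studied in \cite{qiu}. Spectral arguments of this kind have recently given free field limits for planar height functions \cite{dklm,oai}. None of these results is used below. The sources of the ideas in Section \ref{gauge} are given there.

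\subsection{Notation and conventions}

A lattice $k$-form is a function on oriented $k$-cells of $\Z^d$ which changes sign with the orientation. We identify a two-form with a function from $\Z^d$ to $\two\R^d$, using base points. The coboundary is $\dd$, and its adjoint is $\partial$; the symbol $\dd$ also denotes the exterior derivative on $\R^d$. For a random two-form $\xi$ we write $\xi(f)=\sum_pf(p)\xi(p)$. The $\ell^2$ or $L^2$ norm of a form is $\|f\|$, and $\|Y\|_r$ is the $L^r$ norm of a random variable. We put $\cov(Y,b)=\E[Yb]-\E Y\,\E b$, also for complex $b$. For a matrix $\Gamma$ we write $\Gamma[v]=\inprod{v}{\Gamma v}$.

For a Schwartz form $f$ on $\R^d$, let $f_L(x)=L^{-d/2}f(x/L)$. Then
\begin{equation}\label{riemann}
\|f_L\|\to\|f\|,\qquad \|L\,\dd(f_L)-(\dd f)_L\|\to0 .
\end{equation}
Fourier transforms are taken with $e^{-ik\cdot x}$. The operator $\Pi$ is the Fourier multiplier $\Pi(k)$, the orthogonal projection onto $\two(k^\perp)$. The kernel of $\Pi(k)$ is $k\wedge\R^d$.

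A \emph{mirror} is a hyperplane $\{x\cdot\nu=c\}$, where $\nu=e_i$ or $\nu=e_i\pm e_j$ with $i\neq j$, and $c\in\frac12|\nu|^2\Z$. The reflection $\rho$ in a mirror preserves $\Z^d$ and acts on oriented cells. Given $\xi$, let $\F_\pm$ be generated by the $\xi(p)$ for which $p$ meets the open half-space $\{\pm(x\cdot\nu-c)>0\}$. Let $\Theta$ act on functions of $\xi$ by the substitution
$$\xi(p)\mapsto-\xi(\rho p).$$
The minus sign is the appropriate one for a dual field. We call $\xi$ \emph{reflection positive} if $\E[Y\,\Theta Y]\ge0$ for every mirror and all real $Y\in L^2(\F_+)$. Translation of observables by $x$ is denoted $\tau_x$, so that $\tau_x\xi(p)=\xi(p+x)$.

\section{Two abstract normal approximation theorems}\label{abstract}

The first theorem resembles \cite[Theorems 4 and 5]{cm}. The scalar regression coefficient is replaced by an operator, and only exponential test functions are used, so that the dimension does not enter.

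\begin{thm}\label{pairs}
Let $V$ be a real vector space and $P:V\to V$ a linear map. Let $X$ and $X'$ be linear maps from $V$ to real random variables with third moments, such that $X(v)$ and $X'(v)$ have the same law for each $v$. Put $\Delta(v)=X'(v)-X(Pv)$ and
$$r(v)=\big|\E\big[\Delta(v)e^{iX(Pv)}\big]\big|+\big|\cov\big(\Delta(v)^2,e^{iX(Pv)}\big)\big|+\E|\Delta(v)|^3 .$$
Then for every $v\in V$ and $N\ge1$,
\begin{equation}\label{pairbound}
\Big|\E e^{iX(v)}-\exp\Big(-\frac12\sum_{n<N}\E\Delta(P^nv)^2\Big)\Big|\le\E|X(P^Nv)|+\sum_{n<N}r(P^nv),
\end{equation}
where the sums start at $n=0$.
\end{thm}

\begin{proof}
Let $\varphi(v)=\E e^{iX(v)}$ and $\sigma^2=\E\Delta(v)^2$. Equality of laws gives $\varphi(v)=\E[e^{i\Delta(v)}e^{iX(Pv)}]$. Expand the first factor to second order, with an error of at most $|\Delta(v)|^3/6$. Since
$$|e^{-\sigma^2/2}-1+\sigma^2/2|\le\sigma^3/4\le\E|\Delta(v)|^3/4,$$
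we obtain $|\varphi(v)-e^{-\sigma^2/2}\varphi(Pv)|\le r(v)$. Iterate $N$ times, and use $|\varphi(P^Nv)-1|\le\E|X(P^Nv)|$.
\end{proof}

\noindent{\em Remarks.}
\begin{enumerate}
\item For $P=1-\lambda$, the three terms of $r$ measure the three conditions of \cite{cm}. As in that paper, only equality of laws is needed. Matrix regression coefficients were introduced by Reinert and R\"ollin \cite{rr}. The iteration takes the place of the semigroup solution of the Stein equation; it is also familiar from the martingale central limit theorem.
\item We shall use the theorem as follows. The variable $X(v)$ depends on $L$ and has bounded fourth moments, while $X'$ and $P$ depend also on $\epsilon$, and $N=R/\epsilon$. Suppose that for each $t\in\R$ the right side of \eqref{pairbound}, evaluated at $tv$, vanishes on taking upper limits as $L\to\infty$, $\epsilon\to0$ and $R\to\infty$, in that order. The exponent in \eqref{pairbound} is proportional to $t^2$. Hence every subsequential limit of $X(v)$ has characteristic function $e^{-t^2s^2/2}$ for $t\ne0$, with $s\in[0,\infty]$. Continuity at zero excludes $s=\infty$, and $s^2$ is the limit of the variances by uniform integrability.
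\end{enumerate}

\medskip

The second theorem concerns conserved random two-forms. It requires no rate of mixing and no Gibbs property.

\begin{thm}\label{forms}
Let $d\ge4$, and let $\xi$ be a random real two-form on $\Z^d$ with $\partial\xi=0$. Suppose that the following conditions hold.
\begin{enumerate}
\item The law of $\xi$ is invariant under $\xi\mapsto-\xi$ and under the symmetries of $\Z^d$, and it is mixing under translations.
\item $\xi$ is reflection positive.
\item There is a constant $A$ such that $\|\xi(f)\|_4\le A\|f\|$ for all finitely supported $f$.
\end{enumerate}
Then there is $K\ge0$ such that, for each Schwartz two-form $f$, the variable $\xi(f_L)$ converges in law and in variance to a centered Gaussian with variance $K\|\Pi f\|^2$. Furthermore,
\begin{equation}\label{xipoint}
\E\big[\xi(x,I)\xi(0,J)\big]=-KM_{IJ}(x)+o(|x|^{-d}).
\end{equation}
\end{thm}

\section{Proof of Theorem \ref{forms}}\label{proof}

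By condition (3), $\xi(f)$ is defined for all $f\in\ell^2$, and $\xi(\dd a)=0$ for all $a\in\ell^2$. By (3) and \eqref{riemann}, test forms may be approximated in $L^2$. The Cauchy--Schwarz inequality for the form $\E[Y\,\Theta Y']$ gives
\begin{equation}\label{cs}
|\E[Yb]|^2\le\E[Y\,\Theta Y]\;\E|b|^2\qquad\text{for real }Y\in L^2(\F_+)\text{ and all }b\in L^2(\F_-).
\end{equation}

\subsection{The covariance}

Let $H_{IJ}(x)=\E[\xi(x,I)\xi(0,J)]$. By (3), its Fourier transform is a Hermitian matrix function with $0\le\hH\le A^2$, and
\begin{equation}\label{plancherel}
\E\,\xi(f)^2=\int_{[-\pi,\pi]^d}\hH(k)[\hat f(k)]\,\frac{dk}{(2\pi)^d}.
\end{equation}
The identity $\xi(\dd a)=0$ becomes
\begin{equation}\label{conserve}
\hH(k)\big(\zeta(k)\wedge v\big)=0\quad\text{for all }v,\qquad\text{where }\zeta(k)=(e^{ik_j}-1)_{j=1}^d .
\end{equation}

\begin{lemma}\label{symbol}
The function $\hH$ is smooth away from $2\pi\Z^d$, and $|D^\alpha\hH(k)|\le C_\alpha|k|^{-|\alpha|}$ on $[-\pi,\pi]^d\setminus\{0\}$ for every multi-index $\alpha$. For $I=\{2,3\}$, the limit $K=\lim_{s\to0}\hH_{II}(se_1)$ exists.
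\end{lemma}

\begin{proof}
Fix $\nu$ and the mirror $\{x\cdot\nu=0\}$. Form the Hilbert space of $L^2(\F_+)$ with inner product $(Y,Y')=\E[\overline{\Theta Y}\,Y']$, and denote its norm by $|\cdot|_\Theta$; thus $|Y|_\Theta\le\|Y\|_2$. The translation $T=\tau_\nu$ is symmetric on this space. It is a contraction, as one sees by iterating $|TY|_\Theta^2\le|Y|_\Theta|T^2Y|_\Theta$. It is nonnegative, by reflection positivity in the mirror $\{x\cdot\nu=|\nu|^2/2\}$.

Let $Y=\sum_y\chi(y)\xi(p+y)$, where $y$ ranges over $\Z^d\cap\nu^\perp$ and $p$ lies on the positive side. Since $0\le T\le1$,
$$|T^nY|_\Theta\le\Big|\frac1n\sum_{t=0}^{n-1}T^tY\Big|_\Theta\le An^{-1/2}\|\chi\|.$$
Also $\|(1-T)^rT^n\|\le C_rn^{-r}$. Splitting $T^t$ into three nearly equal powers gives, for two such variables and $t\ge3$,
\begin{equation}\label{Tbound}
|(Y,(1-T)^rT^tY')|\le C_rt^{-r-1}\|\chi\|\|\chi'\|.
\end{equation}
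Fix $I$, $J$ and $x_0\in\Z^d$, and let $c_t(k)=\sum_yH_{IJ}(x_0+t\nu+y)e^{-ik\cdot y}$. For suitable plaquettes, and after a bounded shift of $t$, \eqref{Tbound} bounds the norm of the convolution operator whose multiplier is the $r$th difference of $c_t$ in $t$. So this difference is at most $C_r(1+|t|)^{-r-1}$ for almost every $k$. Negative $t$ are covered by $H_{IJ}(-x)=H_{JI}(x)$, and bounded $t$ by (3).

Cut the series $\sum_tc_t(k)e^{-its}$ smoothly into pieces with $|t|\asymp2^j$, and let $\delta=\dist(s,2\pi\Z)$. Summation by parts bounds the $r$th derivative of a piece by $C_r2^{jr}\min\{1,(2^j\delta)^{-r-1}\}$. The sum over $j$ is $O(\delta^{-r})$ for $r\ge1$, and at most logarithmic for $r=0$. Now $\hH_{IJ}(k)$ is the sum of
$$e^{-ik\cdot x_0}\sum_tc_t(k)e^{-itk\cdot\nu}$$
over representatives $x_0$ of the at most two cosets of $\Z\nu+(\Z^d\cap\nu^\perp)$, and $c_t$ is constant in the direction $\nu$. Therefore, in the sense of distributions on $\{k\cdot\nu\notin2\pi\Z\}$,
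\begin{equation}\label{pure}
|(\nu\cdot\nabla)^r\hH(k)|\le C_r\,\dist(k\cdot\nu,2\pi\Z)^{-r}.
\end{equation}

Given $k\in[-\pi,\pi]^d\setminus\{0\}$, suppose that $|k_1|=\max_j|k_j|$. Put $\nu_1=e_1$. For $j\ge2$, put $\nu_j=e_j$ if $|k_j|\ge|k_1|/2$, and $\nu_j=e_1+e_j$ otherwise. These vectors form a basis. On the ball of radius $|k_1|/8$ about $k$, the distance in \eqref{pure} is at least $|k_1|/4$ for each of them. Rescale the ball to unit size and multiply $\hH$ by a smooth cutoff. The result has bounded derivatives of every order along each $\nu_j$. Plancherel's theorem and the Sobolev embedding then bound all its mixed derivatives. This proves the first assertion.

For the second, take $\nu=e_1$, $x_0=0$ and $I=J=\{2,3\}$. Reflection positivity in $\{x_1=t/2\}$ shows that $c_t\le0$ almost everywhere for $t\ne0$. Since $\hH$ is bounded and continuous off the origin, $c_t$ is continuous, and so $c_t(0)\le0$. The numbers $c_t(0)$ are the Fourier coefficients of the bounded function $s\mapsto\hH_{II}(se_1)$. Its Fej\'er means at zero are bounded, so $\sum_t|c_t(0)|<\infty$. The function therefore extends continuously to $s=0$.
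\end{proof}

\begin{prop}\label{covariance}
As $L\to\infty$, $\hH(k/L)\to K\Pi(k)$, with all derivatives, locally uniformly on $\R^d\setminus\{0\}$.
\end{prop}

\begin{proof}
By Lemma \ref{symbol}, it is enough to identify a subsequential limit $\Gamma$. It satisfies the derivative bounds of the lemma, and it is covariant under signed permutations of coordinates. In particular $\Gamma(k)=\Gamma(-k)=\overline{\Gamma(k)}$. By \eqref{conserve}, $\Gamma=\Pi\Gamma\Pi$. On a coordinate axis, sign changes show that $\Gamma$ is diagonal, and so $\Gamma=K\Pi$ there. By \eqref{plancherel}, along the subsequence, the covariances of the $\xi(f_L)$ converge to those given by the multiplier $\Gamma$.

Let $\omega=\nu/|\nu|$ be a unit mirror normal, let $\rho$ be the reflection in $\omega^\perp$, and let $0\neq q\in\omega^\perp$.

\medskip

{\bf Claim:} If $v\in\two\R^d$ and $\rho v=\pm v$, there are a constant $c$ and a positive measure $\sigma$ on $(0,\infty)$ such that
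\begin{equation}\label{KL}
\Gamma(q+r\omega)[v]=c\mp\int\frac{\sigma(dE)}{r^2+E^2},\qquad r\in\R .
\end{equation}

\medskip

The left side is an even function $g(r)$, with $g^{(j)}(r)=O((1+|r|)^{-j})$. Let $\check g$ be its inverse Fourier transform. Then $t\check g\in L^2$, and $t^2\check g$ and $t^3\check g$ are bounded and continuous. So $\check g$ is a continuous function off zero, and $t\check g$ is an integrable function.

Apply reflection positivity to $\xi(f_L)$ with $f(x)=\psi(x\cdot\omega)\chi(x_\perp)v$, where $\psi\in C_c^\infty(0,\infty)$ and $x_\perp$ is the projection of $x$ onto $\omega^\perp$. Pass to the limit, and let $|\hat\chi|^2$ concentrate at $\pm q$. This gives
$$\mp\iint\psi(s)\psi(t)\,\check g(s+t)\,ds\,dt\ge0.$$
By the Bernstein--Widder theorem \cite[Chapter VI, \S21]{widder}, a continuous function $G$ on $(0,\infty)$ for which $G(s+t)$ is a positive semidefinite kernel is the Laplace transform of a positive measure on $\R$. As $\check g$ vanishes at infinity, $\mp\check g(t)=\int_{(0,\infty)}e^{-E|t|}\sigma_0(dE)$ for $t\neq0$. Hence
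$$g'(r)=-2\int_0^\infty t\check g(t)\sin(rt)\,dt=\pm\int\frac{4Er}{(r^2+E^2)^2}\,\sigma_0(dE).$$
Integrate from $|r|$ to infinity and recall that $g$ is bounded. This proves the claim, with $\sigma=2E\sigma_0$.

Write $k=q+r\omega$ and $W=\{q,\omega\}^\perp$, and let $e=(|q|\omega-rq/|q|)/|k|$. Then
\begin{equation}\label{split}
\two(k^\perp)=\two W\oplus(e\wedge W).
\end{equation}
For $u\in W$ we have $\Pi(k)(\omega\wedge u)=\frac{|q|}{|k|}e\wedge u$ and $\Pi(k)(q\wedge u)=-\frac{r|q|}{|k|}e\wedge u$. Apply the claim to $\omega\wedge u$, with $|u|=1$. Since $\Gamma$ is bounded, the constant in \eqref{KL} vanishes, and
\begin{equation}\label{hu}
h_u(r):=\frac{\Gamma(k)[e\wedge u]}{r^2+|q|^2}=\int\frac{\sigma_u(dE)}{r^2+E^2}
\end{equation}
for a positive measure $\sigma_u$.

We now use induction. Suppose that $\Gamma=K\Pi$ at all nonzero points with at most $j$ nonzero coordinates, and let $k$ have $j+1$ nonzero coordinates.

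\emph{Coordinate mirrors give $\Gamma(k)\le K\Pi(k)$.} Take $\omega=e_i$ with $k_i\ne0$, so that $\Gamma(q)=K\Pi(q)$. The gradient bound gives $|\Gamma(q+r\omega)-\Gamma(r\omega)|\le C|q|/|r|$. Hence $\Gamma(q+r\omega)\to K\Pi(\omega)$ as $r\to\infty$. By \eqref{KL},
$$\Gamma(q)[v]\le\Gamma(k)[v]\le K|v|^2\qquad\text{for }v\in\two(\omega^\perp).$$
For $v\in\two W$ the two outer terms are equal. Such $v$ therefore lie in the kernel of the nonnegative form $K-\Gamma(k)$ on $\two(\omega^\perp)$, and so $\inprod{v}{\Gamma(k)(q\wedge u)}=0$ for $u\in W$. Thus $\Gamma(k)$ is block diagonal in \eqref{split}, and equals $K$ on the first block.

For the second block, letting $r\to\infty$ in \eqref{hu} shows that $\sigma_u$ has mass $K$, and setting $r=0$ gives $\int E^{-2}\sigma_u(dE)=K/|q|^2$. Jensen's inequality for the concave function $x\mapsto x/(1+r^2x)$, with $x=E^{-2}$, yields $h_u(r)\le K/(r^2+|q|^2)$. This is the required bound. If $K=0$, it also completes the induction step.

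\emph{Diagonal mirrors give equality.} Suppose that $K>0$ and, by symmetry, that $k_1,k_2>0$. Take $\omega=(e_1-e_2)/\sqrt2$ and consider the line $q+\R\omega$ through $k$. Its points have at most $j+1$ nonzero coordinates, so $\Gamma\le K\Pi$ on it. At $r_0=(k_1+k_2)/\sqrt2>0$ the second coordinate vanishes, so $\Gamma=K\Pi$ there.

For $v\in\two W$, the function \eqref{KL} attains its maximum at $r_0$. This forces $\sigma=0$, so the function equals $K|v|^2$ on the whole line. For $u\in W$, the Cauchy--Schwarz inequality in \eqref{hu} shows that $1/h_u$ is concave in $r^2$. Then $1/h_u-(r^2+|q|^2)/K$ is a nonnegative concave function of $r^2>0$ with a zero at $r_0^2$, and it vanishes identically. By \eqref{split}, the nonnegative matrix $K\Pi-\Gamma$ has trace zero on the line, and so it is zero.
\end{proof}

The proposition and \eqref{plancherel} give $\E\,\xi(f_L)^2\to K\|\Pi f\|^2$. They also give \eqref{xipoint}. Let $\chi$ be a smooth cutoff which equals one near the origin and is supported in $(-\pi,\pi)^d$. Then $|k|^{|\alpha|}D^\alpha(\hH-K\chi\Pi)\to0$ as $k\to0$. By integration by parts, a smooth dyadic piece of $\hH-K\chi\Pi$ with $|k|\asymp2^{-j}$ has inverse transform at most
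$$\delta_j2^{-jd}\min\{1,(2^j/|x|)^{d+1}\},\qquad\text{where }\delta_j\to0.$$
The sum over $j$ is $o(|x|^{-d})$. The inverse transform of $\chi\Pi$ differs from $-M(x)$ by a term which decreases rapidly as $|x|\to\infty$, and \eqref{xipoint} follows.

\subsection{Conditional second moments}

Fix a coordinate $x_j$, regarded as time, and let $\tau=\tau_{e_j}$. \emph{Layer $t$} consists of the plaquettes whose base point has $x_j=t$. The \emph{past} is the $\sigma$-field generated by the layers $t\le-1$. A plaquette is \emph{normal} if $j$ is one of its two directions, and \emph{tangential} otherwise. A form is \emph{pure} if it is supported on plaquettes of one kind. For $h\in\ell^2$ supported in layer $0$, put
$$S_m=S_m(h)=\sum_{t=0}^{m-1}\tau^t\xi(h),\qquad\text{so that}\quad\|S_m\|_4\le A\sqrt m\,\|h\|.$$
If $h$ is normal, use the mirror $\{x_j=0\}$ and put $s=1$. If $h$ is tangential, use $\{x_j=-\frac12\}$ and put $s=-1$. In either case $\F_-$ is the past, $S_m$ is $\F_+$-measurable, and $\Theta S_m=s\tau^{-m}S_m$. In particular,
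\begin{equation}\label{osnorm}
\E[S_m\Theta S_m]=\tfrac12\big|\E S_{2m}^2-2\E S_m^2\big|.
\end{equation}

\begin{lemma}\label{twoscale}
Let $b$ be measurable with respect to the past, with $|b|\le1$ and $\|\tau^nb-b\|_2\le\eta\sqrt n$ for all $n\ge1$. Let $\ell\le m$ be powers of two, and let $h,h'$ be supported in layer $0$, with norms at most one. The following hold with $C$ depending only on $A$.
\begin{enumerate}
\item If $h$ is pure and $D=S_m^2/m-S_\ell^2/\ell$, then
$$|\E[bD]|\le C\big(|\E D|^{1/2}+\eta\sqrt m\big).$$
\item If $h$ is normal and $h'$ is tangential, then
$$\frac1m\big|\E[b\,S_m(h)S_m(h')]\big|\le C\big((\eta\sqrt m)^{1/2}+m^{-1/2}\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $b$ is real. For $|c|\le1$, let $B=(1+cb)(1+c\,\Theta b)$. Then $\Theta B=B$ and $\|\tau^nB-B\|_2\le4|c|\eta\sqrt n$. Since $\tau^{-n}S_{2n}=S_n+s\,\Theta S_n$,
$$\E\big[(\tau^nB)S_{2n}^2\big]=2\E[BS_n^2]+2s\,\E[Y\Theta Y],\qquad Y=(1+c\,\Theta b)S_n\in L^2(\F_+).$$
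The last expectation is nonnegative. Hence
$$s\left(\frac{\E[BS_{2n}^2]}{2n}-\frac{\E[BS_n^2]}{n}\right)\ge-C|c|\eta\sqrt n .$$
Summing over $n=\ell,2\ell,\dots,m/2$ gives $s\,\E[BD]\ge-C|c|\eta\sqrt m$. Next, $\E[(\Theta b)S_n^2]=\E[(\tau^nb)S_n^2]$, so $\E[(\Theta b)D]$ and $\E[bD]$ differ by at most $C\eta\sqrt m$. Expanding $B$ and choosing the sign of $c$ suitably, we find
$$2|c|\,|\E[bD]|\le|\E D|+Cc^2+C|c|\eta\sqrt m.$$
Optimizing over $|c|\in(0,1]$ proves (1), since $|\E D|\le C$.

For (2), let $Y=S_m(h)\big(S_m(h')-\xi(h')\big)/m$. It differs from $S_m(h)S_m(h')/m$ by at most $Cm^{-1/2}$ in $L^2$. For the mirror $\{x_j=0\}$ we have $Y\in L^2(\F_+)$ and $\Theta Y=-\tau^{-m}Y$. The sum $Y_n=\sum_{i=0}^{n-1}\tau^{im}Y$ then satisfies $\Theta Y_n=-\tau^{-nm}Y_n$, and reflection positivity gives $\E Y_{2n}^2\le2\E Y_n^2$. So $\|Y_n/n\|_2\le Cn^{-1/2}$ when $n$ is a power of two. By stationarity,
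$$|\E[bY]|=\Big|\frac1n\sum_{i=0}^{n-1}\E\big[(\tau^{im}b)(\tau^{im}Y)\big]\Big|\le Cn^{-1/2}+C\eta\sqrt{nm}.$$
If $\eta\sqrt m\le1$, optimize over $n$. Otherwise the assertion is trivial.
\end{proof}

\subsection{Construction of the pairs}

It remains to prove normality. From now on $L$ and $1/\epsilon$ are powers of two, and $m=\epsilon L$. This loses nothing. A general $L$ equals $\lambda2^n$ with $\lambda\in[1,2]$, and along a subsequence on which $\lambda$ converges, the factor $\lambda$ can be absorbed into $f$ with an error that vanishes in $\ell^2$.

For $0\le j\le d$, a \emph{$j$-profile} is a function $f:\Z^j\times\R^{d-j}\to\two\R^d$ which has finite support in the first variable, and whose Fourier transform in the second is smooth and compactly supported. Put
$$f_L(z,y)=L^{-(d-j)/2}f(z,y/L).$$
The variance of $\xi(f_L)$ converges as $L\to\infty$. For $j=0$ this was shown above. For $j\ge1$ it follows from \eqref{plancherel} by dominated convergence, because $\hH$ is bounded and continuous off the origin. Consider two statements, each made for all $j$-profiles $f$:
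\begin{itemize}
\item[$(G_j)$] $\xi(f_L)$ converges in law to a centered Gaussian.
\item[$(A_j)$] $\displaystyle\lim_{n\to\infty}\limsup_{L\to\infty}\Big\|\frac1n\sum_{i=0}^{n-1}\tau_{e_j}^i\xi(f_L)^2-\E\,\xi(f_L)^2\Big\|_1=0.$
\end{itemize}
The statement $(A_d)$ holds by mixing, and $(G_0)$ is our goal. We shall prove
$$(A_d)\Rightarrow(G_{d-1})\Rightarrow(A_{d-1})\Rightarrow\cdots\Rightarrow(A_1)\Rightarrow(G_0).$$

\begin{proof}[Proof that $(G_j)$ implies $(A_j)$, for $j\geq1$]
Linear combinations of translates of $f$ in the direction $e_j$ are $j$-profiles. So $(\tau_{e_j}^i\xi(f_L))_{0\le i<n}$ converges to a centered Gaussian vector. By (3), the squares are uniformly integrable, and the limiting covariance matrix $\Sigma$ has operator norm bounded uniformly in $n$. For the Gaussian vector, the average of the squares has variance $2n^{-2}\operatorname{Tr}\Sigma^2=O(1/n)$.
\end{proof}

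For the other implications, fix $0\le j<d$, assume $(A_{j+1})$, and take $x_{j+1}$ as time. A \emph{layer profile} is a $(j+1)$-profile $h$ supported in layer $0$. When $j=0$ we also require $h$ to be tangential, so that it is a two-form on $\R^{d-1}$. Let $v_L(n)=\E S_n(h_L)^2/n$. By \eqref{plancherel}, this is an integral of $\hH$ against a Fej\'er kernel in $k_{j+1}$.

If $j\ge1$, continuity of $\hH$ at points with $(k_1,\dots,k_j)\ne0$ shows that
\begin{equation}\label{vlow}
v_L(n)\text{ has a limit as }n,L\to\infty\text{ jointly.}
\end{equation}
If $j=0$, write $k=(k_1,q)$. Proposition \ref{covariance} gives $\lim_{\ell}\lim_Lv_L(\ell)=K\|h\|^2$ and
\begin{equation}\label{vtop}
\lim_{L\to\infty}v_L(\epsilon L)=K\int\frac1\epsilon\Big|\int_0^\epsilon e^{ik_1t}dt\Big|^2\,|\Pi(k)\hat h(q)|^2\frac{dk}{(2\pi)^d}.
\end{equation}
Here $|\hat h|^2-|\Pi(k)\hat h|^2\le|q|^2|\hat h|^2/|k|^2$, and the kernel in $k_1$ is at most $\epsilon$. So \eqref{vtop} differs from $K\|h\|^2$ by at most $C\epsilon\int|q||\hat h|^2dq$. It equals $K\|h\|^2$ if $h$ is divergence-free.

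\begin{lemma}\label{quad}
Assume $(A_{j+1})$, and let $h$ be a layer profile. Let $b_L$ be measurable with respect to the past, with $|b_L|\le1$, and suppose that $\|\tau^nb_L-b_L\|_2\le C_0\sqrt{n/L}$ for all $n$ when $L$ is large. Then
$$\limsup_{L\to\infty}\big|\cov\big(L^{-1}S_m(h_L)^2,b_L\big)\big|\le C\epsilon^{5/4}.$$
The constant depends only on $d$, $A$, $C_0$, and on bounds for $\|h\|$ and for the support of $\hat h$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{twoscale} with $\eta=C_0L^{-1/2}$, so that $\eta\sqrt m=C_0\sqrt\epsilon$. Suppose first that $h$ is pure, and fix $\ell$. By stationarity, replacing $S_\ell^2$ by the average of $n$ consecutive translates changes $\cov(S_\ell^2,b_L)$ by $O(\ell\eta\sqrt n)$. The variable $S_\ell$ is of the form $\xi(f_L)$ for a $(j+1)$-profile $f$. So $(A_{j+1})$ gives $\cov(S_\ell^2,b_L)\to0$, and part (1) of the lemma yields
$$\limsup_L|\cov(S_m^2/m,b_L)|\le C\limsup_L|v_L(m)-v_L(\ell)|^{1/2}+C\sqrt\epsilon.$$
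As $\ell\to\infty$, the right side becomes at most $C\sqrt\epsilon$, by \eqref{vlow} or \eqref{vtop}.

A general $h$ is the sum of two pure profiles. The cross term contributes at most $C\epsilon^{1/4}$, by part (2) applied to $b_L$ and to the constant $1$. Multiplying by $m/L=\epsilon$ finishes the proof.
\end{proof}

Let $V_0$ be the space of step functions $w$ from $(-\infty,0)$ to layer profiles which have bounded support and are constant on the intervals $[n\epsilon,(n+1)\epsilon)$. Define
$$X_0(w)=L^{-1/2}\sum_{t\le-1}\tau^t\xi\big(w(t/L)_L\big),\qquad(P_0w)(s)=w(s-\epsilon)\quad(s<0).$$
Then $X_0(w)$ is measurable with respect to the past, and
\begin{equation}\label{shift}
\tau^mX_0(w)=X_0(P_0w)+L^{-1/2}S_m(h_L),\qquad h=w(-\epsilon).
\end{equation}
Fix a step function $w$ with dyadic break points; it lies in $V_0$ for all small $\epsilon$. Each $P_0^nw$ takes its values among those of $w$ and has no more jumps than $w$. By (3), for large $L$,
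\begin{equation}\label{slow}
\|\tau^iX_0(P_0^nw)-X_0(P_0^nw)\|_2\le C\sqrt{i/L},
\end{equation}
where $C$ does not depend on $i$, $n$ or $\epsilon$.

\begin{proof}[Proof that $(A_{j+1})$ implies $(G_j)$, for $j\ge1$]
A $j$-profile can be approximated by step functions of $x_{j+1}$, which can then be translated into the past. So it suffices to treat $X_0(w)$. Apply Theorem \ref{pairs} with $X=X_0$, $X'=\tau^mX_0$ and $P=P_0$. By \eqref{shift}, each $\Delta(P_0^nw)$ equals $L^{-1/2}S_m(h_L)$ for a value $h$ of $w$.

The first term of $r(P_0^nw)$ tends to zero as $L\to\infty$, by \eqref{cs}, \eqref{osnorm} and \eqref{vlow} applied to the two pure parts of $h$. The second has upper limit at most $C\epsilon^{5/4}$, by \eqref{slow} and Lemma \ref{quad}. The third is at most $C\epsilon^{3/2}$. If $N=R/\epsilon$ with $R$ a large integer, then $P_0^Nw=0$, so the right side of \eqref{pairbound} has upper limit at most $CR\epsilon^{1/4}$. The second remark after Theorem \ref{pairs} now applies.
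\end{proof}

\begin{proof}[Proof that $(A_1)$ implies $(G_0)$]
By density, assume that $\hat f$ is smooth with compact support in $\{k_1\ne0,\ q\ne0\}$. Integrating the normal part of $f$ in $x_1$, we can write $f=\dd a+f'$, where $a$ and $f'$ are Schwartz forms and $f'$ is tangential. By \eqref{riemann}, $\xi((\dd a)_L)\to0$ in $L^2$. So it again suffices to treat $X_0(w)$. We may restrict throughout to forms on $\R^{d-1}$ whose Fourier transforms are smooth and supported in a fixed compact set not containing $0$.

This time the conditional mean of the increment does not vanish. To describe it, let $g$ be a divergence-free one-form on $\R^{d-1}$. Regard $e_1\wedge g$ as a $1$-profile in layer $0$, and put
$$Y(g)=L^{1/2}\,\tau^{-1}\xi\big((e_1\wedge g)_L\big).$$
For the mirror $\{x_1=-\frac12\}$, this variable is measurable with respect to both $\F_+$ and $\F_-$, and $\Theta\tau^iY(g)=\tau^{-i}Y(g)$. In particular $(Y,\tau^mY)$ is an exchangeable pair. The conservation law, applied to the one-form $g_L$ placed in each of the hyperplanes $x_1=0,\dots,i-1$, gives
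\begin{equation}\label{faraday}
\tau^iY(g)-Y(g)=L^{-1/2}S_i\big(L\,\dd(g_L)\big),
\end{equation}
where $\dd$ is now the coboundary of $\Z^{d-1}$. Hence, for large $L$,
\begin{equation}\label{Ybounds}
\|\tau^iY(g)-Y(g)\|_4\le C\|g\|\sqrt{i/L},\qquad\|Y(g)\|_4\le C\|g\|.
\end{equation}
The second bound follows from the first by comparing $Y(g)$ with $L^{-1}\sum_{i=0}^{L-1}\tau^iY(g)$, to which (3) applies.

By \eqref{conserve}, $\hH(k/L)[e_1\wedge\hat g(q)]\le C|\hat g(q)|^2\min\{1,|q|^2/k_1^2\}$ for $|k_1|\le\pi L$. Also $\Pi(k)[e_1\wedge\hat g]=|q|^2|\hat g|^2/|k|^2$, since $\hat g(q)\perp q$. Proposition \ref{covariance}, dominated convergence and integration in $k_1$ therefore give, for dyadic $t$,
\begin{equation}\label{OU}
\E\big[Y(g)\,\tau^{tL}Y(g')\big]\longrightarrow\frac K2\int|q|\,e^{-|t||q|}\inprod{\hat g(q)}{\hat g'(q)}\frac{dq}{(2\pi)^{d-1}}.
\end{equation}
Let $Q_\epsilon$ be the Fourier multiplier $e^{-\epsilon|q|}$, and put $Z(g)=\tau^mY(g)-Y(Q_\epsilon g)$. By \eqref{OU}, the four terms in the expansion of $\E[Z\,\Theta Z]$ cancel in the limit, so
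\begin{equation}\label{regress}
\E[Z(g)\,\Theta Z(g)]\to0 .
\end{equation}
In view of \eqref{cs}, this is the linear regression condition.

Every two-form $h$ in our class has a Hodge decomposition $h=\dd Gh+h^\circ$. Here the one-form $Gh$ and the two-form $h^\circ$ are divergence-free, and are obtained from $h$ by Fourier multipliers which are smooth off the origin. Apply Theorem \ref{pairs} on the space of pairs $(w,g)$, with
$$X(w,g)=X_0(w)+Y(g),\qquad X'=\tau^mX,$$
$$P(w,g)=\big(P_0w,\;Q_\epsilon g-(1-Q_\epsilon)Gh\big),\qquad h=w(-\epsilon).$$
By \eqref{shift}, \eqref{faraday} and \eqref{riemann}, up to errors which vanish in $L^4$ as $L\to\infty$,
\begin{align}
\Delta(w,g)&=L^{-1/2}S_m(h^\circ_L)+Z(g+Gh)\label{delta1}\\
&=L^{-1/2}S_m\big((h+\dd g)_L\big)+Y\big((1-Q_\epsilon)(g+Gh)\big).\label{delta2}
\end{align}

Start at $(w,0)$, and let $g_n$ be the second component of $P^n(w,0)$. At each frequency, the recursion for $\hat g_n$ is a convex combination. So $|\hat g_n(q)|$ is at most the largest of the finitely many numbers $|\widehat{Gh}(q)|$, with $h$ a value of $w$. The constants below are therefore independent of $n$ and $\epsilon$.

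The first term of $r(P^n(w,0))$ tends to zero as $L\to\infty$. This follows from \eqref{delta1} and \eqref{cs}, using \eqref{regress} for $Z$, and using \eqref{osnorm} and \eqref{vtop} for the divergence-free form $h^\circ$. The two summands in \eqref{delta2} have $L^4$ norms $O(\sqrt\epsilon)$ and $O(\epsilon)$. So the third term of $r$ has upper limit $O(\epsilon^{3/2})$, and $\Delta^2$ differs from the square of the first summand by $O(\epsilon^{3/2})$ in $L^1$. By \eqref{slow}, \eqref{Ybounds} and Lemma \ref{quad}, the second term of $r$ has upper limit $O(\epsilon^{5/4})$.

Finally, once $P_0^nw=0$ we have $g_{n+1}=Q_\epsilon g_n$. With $N=R/\epsilon$ and $R$ large, the right side of \eqref{pairbound} thus has upper limit at most $Ce^{-cR}+CR\epsilon^{1/4}$, for some $c>0$. The second remark after Theorem \ref{pairs} gives $(G_0)$, and Theorem \ref{forms} is proved.
\end{proof}

\section{Application of Theorem \ref{forms} to the gauge theory}\label{gauge}

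\subsection{The flux field}

Let $\T=\R/2\pi\Z$, and let $\Lambda$ be a box with integer corners. Call a cell \emph{interior} if its center lies in the open box, and let $C^k(\Lambda;\mathbb G)$ be the group of $\mathbb G$-valued $k$-forms supported on interior cells. The coboundary preserves this support condition. The Wilson measure $\mu_{\beta,\Lambda}$ lives on $C^1(\Lambda;\T)$.

A \emph{weight} is a smooth, positive, even function on $\T$ with nonnegative Fourier coefficients. Given a weight $w_p$ for each interior plaquette, let
$$Z(\alpha)=\int_{C^1(\Lambda;\T)}\prod_pw_p\big(\dd\theta(p)+\alpha(p)\big)\,d\theta,\qquad\alpha\in C^2(\Lambda;\R).$$
Let $\mathcal N$ be the orthogonal complement of $\dd C^1(\Lambda;\R)$ in $C^2(\Lambda;\R)$. It consists of the forms whose boundary vanishes on all interior edges. The \emph{flux} is the random integer form $\xi\in\mathcal N$ with probabilities proportional to $\prod_p\hat w_p(\xi(p))$. Expanding each weight in its Fourier series gives
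$$\E e^{i\xi(\alpha)}=Z(\alpha)/Z(0).$$
For the Wilson weight $e^{\beta\cos\varphi}$, this reads
\begin{equation}\label{duality}
\E e^{i\xi(\alpha)}=\E\exp\Big(\beta\sum_p\big[\cos(\dd\theta(p)+\alpha(p))-\cos\dd\theta(p)\big]\Big).
\end{equation}
This duality is standard; see \cite{fs}, and \cite{vel} for its consequences for covariances in spin models.

\begin{lemma}\label{flux}
As $\Lambda\uparrow\R^d$, the measures $\mu_{\beta,\Lambda}$ converge to a mixing measure $\mu_\beta$. The Wilson flux converges in law, with all moments, to a field $\xi$ which satisfies \eqref{duality} for finitely supported $\alpha$, and satisfies the hypotheses of Theorem \ref{forms}.
\end{lemma}

\begin{proof}
We use Ginibre's inequalities \cite{ginibre}. For a measure on a torus with density proportional to $\exp(\sum_\gamma J_\gamma\cos\inprod\gamma\theta)$, where the $\gamma$ are integer vectors and $J_\gamma\ge0$, they state that the functions $\cos\inprod\gamma\theta$ have nonnegative covariances. Their means therefore increase with each $J_\gamma$. Setting $\theta(e)=0$ amounts to sending a coupling to infinity. So $\E e^{i\inprod\gamma\theta}=\E\cos\inprod\gamma\theta$ decreases as $\Lambda$ grows. It follows that $\mu_\beta$ exists, does not depend on the sequence of boxes, and has all lattice symmetries.

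Write $\mathcal W(\gamma)=\E\cos\inprod\gamma\theta$ for the limit. Setting $\theta=0$ outside two large distant boxes shows that
$$\limsup_{|x|\to\infty}\mathcal W(\gamma\pm\tau_x\gamma')\le\mathcal W(\gamma)\mathcal W(\gamma').$$
The average over the two signs is at least $\mathcal W(\gamma)\mathcal W(\gamma')$, by Ginibre's inequality. So both quantities converge to this product, and $\mu_\beta$ is mixing.

In finite volume, both sides of \eqref{duality} are entire in $\alpha$. Taking $\alpha=-if$ gives
$$\E e^{\xi(f)}\le\exp\Big(\beta\sum_p(\cosh f(p)-1)\Big),$$
which is at most $e^\beta$ when $\|f\|\le1$. This proves (3), uniformly in $\Lambda$. The integrand on the right of \eqref{duality} is a continuous local function, so the flux converges in law, and with all moments. The limit has $\partial\xi=0$. The integrand is multiplicative over forms $\alpha$ with disjoint supports, so $\xi$ inherits mixing, as well as the symmetries, from $\mu_\beta$. This proves (1).

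For (2), fix a mirror and a box symmetric about it. A plaquette is of one of four kinds: it meets only the positive open half-space, meets only the negative one, lies in the mirror, or is bisected by it. Write $\xi=\xi_++\xi_-+\xi_0+\xi_b$ accordingly. Reflection reverses the orientation of a bisected plaquette, so $\Theta$ fixes $\xi_b$.

The constraint $\partial\xi(e)=0$ involves only $\xi_b$ if $e$ is bisected, and only $(\xi_\pm,\xi_b)$ if $e$ meets just one open half-space. If $e$ lies in the mirror, the constraint is
$$\partial\xi_0(e)+\partial\xi_+(e)-\partial(\Theta\xi)_+(e)=0.$$
Impose these last constraints by integrating over angles $\theta$ on the interior edges in the mirror, and sum over $\xi_0$. For bounded real $Y=Y(\xi_+,\xi_b)$, this shows that $\E[Y\,\Theta Y]$ is a nonnegative combination, over admissible $\xi_b$, of the numbers
$$\int\prod_{p\text{ in the mirror}}e^{\beta\cos\dd\theta(p)}\,\Big|\sum_{\xi_+}Y(\xi_+,\xi_b)\,e^{i\inprod{\theta}{\partial\xi_+}}\prod_{p}\hat w_p(\xi_+(p))\Big|^2d\theta .$$
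The inner sum respects the constraints on the positive side, and the inner product is over the plaquettes carrying $\xi_+$. These numbers are nonnegative. The inequality passes to the limit for bounded local $Y$, and then to $L^2(\F_+)$ by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be the constant which Theorem \ref{forms} assigns to the flux. Comparing second-order terms in \eqref{duality} gives
\begin{equation}\label{covdual}
\E\,\xi(\alpha)^2=\beta U\|\alpha\|^2-\beta^2\,\E F(\alpha)^2 .
\end{equation}
Thus $K\le\beta U$, and \eqref{pointwise} follows from \eqref{xipoint}.

For large $L$, define $\alpha_L(p)=-\arcsin(f_L(p)/\beta)$. Then $\|\alpha_L+f_L/\beta\|\to0$, and \eqref{duality} becomes
$$\E e^{i\xi(\alpha_L)}=\E e^{F(f_L)-R_L},\qquad R_L=\beta\sum_p\big(1-\cos\alpha_L(p)\big)\cos\dd\theta(p).$$
The left side tends to $\exp(-K\|\Pi f\|^2/2\beta^2)$. The variables $R_L$ are uniformly bounded, and by mixing they converge in $L^2$ to $U\|f\|^2/2\beta$. The same identity for $2f$ shows that $e^{F(f_L)}$ is bounded in $L^2$. Hence
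$$\E e^{F(f_L)}\to\exp\Big(\frac{U\|f\|^2}{2\beta}-\frac{K\|\Pi f\|^2}{2\beta^2}\Big),$$
which is \eqref{mgf}.
\end{proof}

\subsection{The strength of the Maxwell term}

To bound $K$ from below, we compare the Wilson weight with Villain weights. The comparison is a form of Ginibre's duplication argument \cite{ginibre}. Related monotonicity results for integer-valued fields appear in \cite{rsd,ahps,vel}.

\begin{lemma}\label{compare}
Let $\mathcal H$ be a closed connected subgroup of $\T^n$. Let $W_1,W_2$ be positive, even, continuous functions on $\T^n$ such that the kernel $W_1(a-b)W_2(a+b)$ is positive semidefinite. Put $Z_i(\alpha)=\int_{\mathcal H}W_i(\varphi+\alpha)\,d\varphi$. Then for all $\alpha\in\R^n$,
$$\frac{Z_1(\alpha)}{Z_1(0)}\le\frac{Z_2(\alpha)}{Z_2(0)}.$$
\end{lemma}

\begin{proof}
The map $(a,b)\mapsto(a-b,a+b)$ is a surjective endomorphism of $\mathcal H\times\mathcal H$, so it preserves Haar measure. Integrate the kernel, in each variable, against the difference of the Haar measures on $\mathcal H+\alpha/2$ and $\mathcal H-\alpha/2$. The result is $2Z_1(0)Z_2(\alpha)-2Z_1(\alpha)Z_2(0)$, and it is nonnegative.
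\end{proof}

For weights on $\T$, write $w\succeq w'$ if $w(a-b)w'(a+b)$ is positive semidefinite. Such relations can be multiplied, by the Schur product theorem, and $w\succeq1$ for every weight. Take $\mathcal H=\dd C^1(\Lambda;\T)$ in the lemma and expand to second order in $\alpha$. This shows that
\begin{equation}\label{monotone}
w_p\succeq w_p'\text{ for all }p\quad\Longrightarrow\quad\E_w\,\xi(f)^2\ge\E_{w'}\,\xi(f)^2\text{ for all }f.
\end{equation}

Let $w_\beta$ be $e^{\beta\cos\varphi}$ divided by its mean over $\T$. Then $w_\beta\succeq w_\beta$, since the kernel is a multiple of $\exp(2\beta\cos a\cos b)$. The Villain weight is
$$V_T(\varphi)=\sum_{n\in\Z}e^{-Tn^2/2}e^{in\varphi}=\sqrt{2\pi/T}\sum_{n\in\Z}e^{-(\varphi+2\pi n)^2/2T}.$$
Hartman and Watson \cite{hw} proved that for each $\beta>0$ there is a positive random variable $T_\beta$ with $w_\beta=\E V_{T_\beta}$. By Laplace's method, $\E e^{-T_\beta n^2/2}=\hat w_\beta(n)\to e^{-x^2/2}$ when $\beta\to\infty$ and $n/\sqrt\beta\to x$. Hence $\beta T_\beta\to1$ in probability.

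\begin{lemma}\label{wilvil}
If $T\le T'$, then $V_T\succeq V_{T'}$. For all large $\beta$, $w_\beta\succeq V_{20/\beta}$.
\end{lemma}

\begin{proof}
The coefficient of $e^{ija-ikb}$ in $V_T(a-b)V_{T'}(a+b)$ vanishes unless $j\equiv k$ modulo $2$. In that case it equals
\begin{equation}\label{matrix}
e^{-T(j+k)^2/8-T'(j-k)^2/8}=e^{-Tj^2/4}\,e^{-(T'-T)(j-k)^2/8}\,e^{-Tk^2/4}.
\end{equation}
On each parity class, the middle factor is a Toeplitz matrix with symbol $V_{T'-T}$, or the matrix of ones if $T=T'$. This proves the first assertion.

Let $t=10/\beta$ and $\delta=e^{-\pi^2/2t}$. For large $\beta$ we have $V_t\ge\delta$ everywhere. By the semigroup property, $V_T\ge\delta$ for all $T\ge t$. Since $w_\beta(\pi)\le e^{-\beta}$, the probability $\eta=\P(T_\beta>t)$ is at most $e^{-\beta}/\delta$.

Take $T=T_\beta$ and $T'=2t$ in \eqref{matrix}, and average. Let $D$ be the diagonal matrix with entries $e^{-tj^2/2}$. On the event $T\le t$, the symbol is at least $\delta$, so this event contributes a matrix which is at least $\delta(1-\eta)D$. The event $T>t$ contributes a matrix whose entries lie between $0$ and
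$$\eta\,e^{-tj^2/4}e^{-t(j-k)^2/8}e^{-tk^2/4}.$$
By the Schur test, that matrix is at least $-\eta V_t(0)D$. Now $\eta/\delta\le e^{-(1-\pi^2/10)\beta}$ and $V_t(0)=O(\sqrt\beta)$. So the sum is positive semidefinite for large $\beta$.
\end{proof}

The next lemma says that monopoles have little effect on a Villain model at weak coupling. It is the argument of \cite{fs}, in the cluster expansion form used in \cite{kk,dw}. We give the proof because the couplings must be allowed to vary.

\begin{lemma}\label{villain}
Let $d\ge4$. There are $C,c>0$, depending only on $d$, with the following property. Suppose that $0<t\le T_p\le s\le c$ for all interior plaquettes of $\Lambda$. Then the flux with weights $V_{T_p}$ satisfies, for all $f\in C^2(\Lambda;\R)$,
$$\E\,\xi(f)^2\ge\big(1-Ct^{-1}e^{-c/s}\big)Q(f),\qquad Q(f)=\max_{y\in\mathcal N}\Big(2\inprod fy-\sum_pT_py(p)^2\Big).$$
\end{lemma}

\begin{proof}
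The complex $C^\bullet(\Lambda;\Z)$ is a tensor product of $d$ one-dimensional complexes, in each of which $\dd$ is injective with cokernel $\Z$. So it is exact in degrees below $d$, over $\Z$ and over $\R$. On each component of a form of degree below $d$, the Hodge Laplacian is a sum of one-dimensional Laplacians, at least one of which has Dirichlet conditions. Consequently, in a box with sides at most $R$, every closed real three-form $q$ can be written
\begin{equation}\label{poincare}
q=\dd n,\qquad\|n\|\le CR\|q\|,
\end{equation}
with $n$ a real two-form supported on interior cells of that box. This is where $d\ge4$ is used.

Let $y$ be the maximizer for $f$, so that $Q(f)=\sum_pT_py(p)^2\ge t\|y\|^2$. The lattice dual to $\mathcal N\cap C^2(\Lambda;\Z)$ is the projection of $C^2(\Lambda;\Z)$ onto $\mathcal N$. By exactness, its elements correspond bijectively to the closed integer three-forms $q=\dd n$. Poisson summation gives
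$$\E e^{i\lambda\xi(f)}=e^{-\lambda^2Q(f)/2}\,\E_*e^{-2\pi\lambda\inprod ny},$$
where $\E_*$ gives $q$ probability proportional to $e^{-2\pi^2Q(n)}$. Both $Q(n)$ and $\inprod ny$ depend only on $q$; write $\inprod ny=\inprod qg$. Thus
\begin{equation}\label{monopole}
\E\,\xi(f)^2=Q(f)-4\pi^2\,\E_*\inprod qg^2 .
\end{equation}

Since $\|\dd\|^2\le4d$, we have $2\pi^2Q(n)\ge\kappa\|q\|^2$ with $\kappa=\pi^2/(2ds)$. So there is a centered Gaussian three-form $\phi$ such that $e^{-2\pi^2Q(n)}=e^{-\kappa\|q\|^2}\E e^{i\inprod q\phi}$. Put
$$\Xi(\phi)=\sum_{q}e^{-\kappa\|q\|^2}e^{i\inprod q\phi},$$
the sum being over closed integer three-forms.

Call two three-cells adjacent if they lie in a common four-cell. A polymer is a nonzero closed integer three-form $\gamma$ with connected support, and $|\gamma|$ is its $\ell^1$ norm. Two polymers are incompatible if their supports meet or are adjacent. Each $q$ is uniquely a sum of compatible polymers, so $\Xi$ is a polymer partition function.

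We use the Koteck\'y--Preiss theorem \cite{kp}, in the form of \cite[Theorem 5.4]{fv}. Suppose that activities $z$ satisfy $\sum_{\gamma'}|z(\gamma')|e^{|\gamma'|}\le|\gamma|$ for each $\gamma$, where $\gamma'$ ranges over the polymers incompatible with $\gamma$. Then the cluster expansion of the logarithm of the partition function converges absolutely, and the terms containing $\gamma$ have total modulus at most $|z(\gamma)|e^{|\gamma|}$.

At most $C^r$ polymers with $|\gamma|=r$ contain a given cell. So for large $\kappa$ the theorem applies even to the larger activities $e^{-\kappa|\gamma|/2}$. We obtain
$$\log\Xi(\phi)=\sum_{\mathcal C}a_{\mathcal C}\,e^{i\inprod{q_{\mathcal C}}\phi},\qquad\sum_{\mathcal C\text{ covering a given cell}}|a_{\mathcal C}|\,e^{\kappa|\mathcal C|/2}\le1.$$
Here $q_{\mathcal C}$ and $|\mathcal C|$ are the sums of $\gamma$ and of $|\gamma|$ over the cluster $\mathcal C$. The series is real, by the symmetry $\gamma\mapsto-\gamma$, so $\Xi>0$. With primes denoting derivatives in the direction $g$, we have $-\Xi''\le-(\log\Xi)''\,\Xi$. Therefore
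$$\E_*\inprod qg^2=\frac{-\E\,\Xi''(\phi)}{\E\,\Xi(\phi)}\le\sum_{\mathcal C}|a_{\mathcal C}|\inprod{q_{\mathcal C}}g^2 .$$
A cluster with $|\mathcal C|=r$ lies in the interior of a box $\Lambda'\subset\Lambda$ with sides at most $Cr$. By \eqref{poincare}, $\inprod{q_{\mathcal C}}g^2\le Cr^4\sum_{p\subset\Lambda'}y(p)^2$. Summing first over the clusters near each $p$ gives
$$\E_*\inprod qg^2\le C\|y\|^2\sum_{r\ge1}r^{d+4}e^{-\kappa r/2}\le Ce^{-\kappa/2}t^{-1}Q(f).$$
Substituting in \eqref{monopole} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charge}]
Apply Lemma \ref{compare} to two copies $(\varphi,\varphi')$ of the plaquette angles, with $\mathcal H$ the product of two copies of $\dd C^1(\Lambda;\T)$, and
$$W_2=\prod_pw_\beta(\varphi_p)w_{\beta'}(\varphi'_p),\qquad W_1=W_2\prod_pe^{\lambda\cos(\varphi_p-\varphi'_p)}.$$
The kernel is a product of positive semidefinite kernels. Use the shift $(\alpha,\alpha)$, which does not affect the last factor, and let $\lambda\to\infty$, which forces $\varphi=\varphi'$. We obtain
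$$\E_{\beta+\beta'}e^{i\xi(\alpha)}\le\E_\beta e^{i\xi(\alpha)}\;\E_{\beta'}e^{i\xi(\alpha)}.$$
So the variance of $\xi(\alpha)$ is superadditive in $\beta$, and hence so is $K$. In particular $K$ is nondecreasing.

For small $\beta$, correlations of local observables decay exponentially \cite{os}. By \eqref{covdual}, $\hH$ is then continuous at the origin. Since $\Pi(k)$ depends on the direction of $k$, Proposition \ref{covariance} forces $K=0$.

As $K\le\beta$, it remains to show that $\liminf K(\beta)/\beta\ge1$. Fix $\epsilon\in(0,\frac12)$, and put $\beta'=(1-\epsilon)\beta$ and $s=20/(\epsilon\beta)$. The weight $w_\beta$ is proportional to $w_{\beta'}w_{\epsilon\beta}$. By Lemma \ref{wilvil}, $w_\beta\succeq w_{\beta'}V_s$ for large $\beta$.

The flux with weight $w_{\beta'}V_s$ is a mixture of the fluxes with weights $V_{T_p}V_s$. The mixing law is that of independent copies of $T_{\beta'}$, tilted by the partition function $Z(0)$. By its Fourier expansion, $Z(0)$ is nonincreasing in each $T_p$. Put
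$$T_p^*=\min\{s,\max\{T_p,1/\beta\}\}.$$
Then $V_{T_p}V_s\succeq V_{T_p^*}$: compare one factor with $V_{T_p^*}$ by Lemma \ref{wilvil}, and the other with $1$. Since $T_p^*$ is nondecreasing in $T_p$, the tilt can only lower its mean. Before tilting, $\beta'T_p^*$ is bounded and tends to $1$ in probability. So under the mixing law $\E T_p^*\le(1+o(1))/\beta'$ as $\beta\to\infty$, uniformly in $p$ and $\Lambda$.

Let $f$ be finitely supported with $\partial f=0$, and let $\Lambda$ be large enough that $f\in\mathcal N$. Apply \eqref{monotone} twice, and then Lemma \ref{villain} with $t=1/\beta$. Testing $Q$ with $y=\beta'f$ gives
$$\E_\beta\,\xi(f)^2\ge\big(1-C\beta e^{-c/s}\big)\Big(2\beta'\|f\|^2-\beta'^2\sum_pf(p)^2\,\E T_p^*\Big)\ge(1-o(1))\beta'\|f\|^2,$$
uniformly in $f$ and $\Lambda$. The bound passes to infinite volume. Take $f=L\,\partial(g_L)$, where $g$ is a smooth compactly supported three-form whose divergence $f_0$ is nonzero. Then $\Pi f_0=f_0$ and, up to sign, $f$ differs from $(f_0)_L$ by $o(1)$ in $\ell^2$. Letting $L\to\infty$ yields $K(\beta)\ge(1-o(1))(1-\epsilon)\beta$. Since $\epsilon$ was arbitrary, the proof is complete.
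\end{proof}

\end{document}
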